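\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\title{Instanton Bundles and Curves in Twistor Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

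\begin{document}
\maketitle

\begin{abstract}
We show that, in every rank $r\geq 4$, the moduli spaces of framed instanton bundles on $\PP^3$ have exactly the same singularities as the Hilbert scheme of smooth space curves. They have generically nonreduced components, and components which are not unirational. We also determine, in every rank, how their dimension grows with the charge $c$: the order is $c^{3/2}$ for $r=2,3$, and $c^2$ for $r\geq 4$.
\end{abstract}

\section{Introduction}

The subject of this article is the geometry of parameter spaces of curves in a twistor space, away from the locus where they carry a hyperk\"ahler structure. It has been prompted by two examples.

The first is the Hilbert scheme of curves in $\PP^3-\PP^1$, the twistor space of $\mathbb{R}^4$. Bielawski~\cite{Bi} has shown that the curves of degree $d$ whose normal bundle satisfies $H^\ast(N(-2))=0$ form a manifold of dimension $4d$, the real points of which have a pseudo-hyperk\"ahler metric. Outside this open subset the Hilbert scheme behaves badly, as has been known since Mumford~\cite{Mu}.

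The second is the moduli space $\cM_{r,c}$ of framed instanton bundles of rank $r$ and charge $c$ on $\PP^3$. It parameterises sections of the twistor space of the moduli space of ${\rm SU}(r)$-instantons on $\mathbb{R}^4$~\cite{JV1}, and the same condition on the normal bundle defines a smooth open subset of dimension $4rc$. Here the good behaviour was expected to persist everywhere. In rank $2$ this is the classical conjecture that the moduli space $MI(c)$ of mathematical instantons is smooth and irreducible of dimension $8c-3$ \cite[Conjecture~1.2]{CTT}. It holds for $c\leq 5$~\cite{CTT,KO}.

This leads us to ask: {\em how large, and how singular, are the spaces $\cM_{r,c}$?} For $r\geq 4$ the two examples turn out to be equally complicated. {\em A singularity type occurs on one of the spaces $\cM_{r,c}$ if and only if it occurs on the Hilbert scheme of smooth space curves, and every component of this Hilbert scheme is dominated by a component of some $\cM_{r,c}$} (Theorem~\ref{univ}). The statement about singularities is scheme-theoretic. Consequently, there are generically nonreduced components, as well as components which are not unirational.

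The order of growth of the dimension can be determined in all ranks. We shall prove (Theorems~\ref{four}, \ref{upper} and~\ref{growth}) that
\begin{gather*}
c^2+2rc\leq\dim\cM_{r,c}\leq c^2+4rc\qquad\text{if $r\geq 4$},\\
\tfrac{1}{680}\,c^{3/2}\leq\dim\cM_{r,c}\leq 252\,c^{3/2}\qquad\text{if $r=2,3$ and $c\geq 3\cdot 10^7$}.
\end{gather*}
The upper bounds hold for all Zariski tangent spaces. Moreover, $MI(c)$ has components whose dimensions have every order of magnitude between $c$ and $c^{3/2}$, so that the number of its components is unbounded.

These results are incompatible with two published theorems. One is that of Jardim and Verbitsky~\cite{JV2}, according to which $\cM_{r,c}$ is smooth of dimension $4rc$. The other is that of Tikhomirov~\cite{T1,T2}, according to which $MI(c)$ is irreducible. We have not located the faulty steps in their proofs. Our arguments use only standard tools, and the simplest counterexample, at the beginning of Section~\ref{curves}, can be checked in a few lines.

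Pathologies were known for neighbouring moduli problems. Ein~\cite{Ein} found components of excess dimension, and unboundedly many components, for stable rank $2$ bundles which are not instantons. Hauzer and Langer~\cite{HL} studied perverse instantons, including those of rank $0$, which are sheaves on space curves. Jardim, Maican and Tikhomirov~\cite{JMT} used such sheaves to construct additional components of moduli spaces of instanton sheaves which are not locally free. Our construction for $r\geq4$ starts from the same sheaves, but produces vector bundles. The main point is that, for suitable curves, these bundles have no further deformations. In rank $2$ we use instead the spectral curve of a hyperbolic monopole~\cite{At}, in a way suggested by the description of periodic instantons in~\cite{GM}.

Finally, a word about what remains open. We do not know whether nonreduced or irrational components exist for $r=2,3$, and the constants in these two ranks are far from optimal.

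\section{Some background material}

This section fixes the notation and lists the facts which we use. All schemes are over $\CC$, and may have nilpotents.

Let $x,y,\zeta_0,\zeta_1$ be homogeneous coordinates on $\PP^3$, and let $\ell$ be the line $\zeta_0=\zeta_1=0$. Then $Z=\PP^3-\ell$ is the total space of $\cO(1)\oplus\cO(1)$, with projection $\pi:Z\to\PP^1$.

An {\em ADHM datum} consists of matrices $A,B,I,J$ of linear forms in $\zeta=(\zeta_0,\zeta_1)$, of sizes $c\times c$, $c\times c$, $c\times r$ and $r\times c$, such that
\begin{gather}
[A,B]+IJ=0.\label{adhm}
\end{gather}
It defines a complex
\begin{gather}
\cO(-1)^c\xrightarrow{(A-x,\;B-y,\;J)^T}\cO^{2c+r}\xrightarrow{(y-B,\;A-x,\;I)}\cO(1)^c.\label{monad}
\end{gather}
The datum is {\em regular} if the first map is injective, and the second surjective, at every point of $\PP^3$. The cohomology $E$ of~\eqref{monad} is then a vector bundle trivialised on $\ell$, called a {\em framed instanton bundle}. The group ${\rm GL}(c,\CC)$ acts freely on the scheme of regular data, and the quotient is the moduli space $\cM_{r,c}$ of these bundles~\cite{FJ,HL}.

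It follows from~\eqref{monad} that
\begin{gather}
H^0(E(k))=0\quad\text{for $k\leq-1$},\qquad H^1(E(k))=0\quad\text{for $k\leq-2$},\label{van}
\end{gather}
and the same holds for $E^\ast$. We write $\cG=\End E$. The tangent space of $\cM_{r,c}$ at $E$ is $H^1(\cG\otimes\cI_\ell)$, and the Riemann--Roch theorem gives
\begin{gather}
\dim T_E\cM_{r,c}=4rc+h^2(\cG).\label{tangent}
\end{gather}

Let $\Pi$ be a plane containing $\ell$. Since $\cG|_\ell$ is trivial, for $k\leq-1$ we have $H^0(\cG|_\Pi(k))=0$, and the map $H^1(\cG|_\Pi(k-1))\to H^1(\cG|_\Pi(k))$ is injective. Hence
\begin{gather}
h^1(\cG|_\Pi(k))\leq 2rc\quad\text{for $k\leq-1$},\qquad h^2(\cG|_\Pi(k))=0\quad\text{for $k\geq-2$}.\label{plane}
\end{gather}

A {\em mathematical instanton} of charge $c$ is a rank $2$ bundle with $c_1=0$, $c_2=c$ and $H^0(E)=H^1(E(-2))=0$. It is stable, trivial on a general line, and the cohomology of a linear monad~\cite{OSS}. Thus $\cM_{2,c}$ is a ${\rm PGL}(2,\CC)$-bundle over an open subset of $MI(c)$. This subset is dense, because ${\rm PGL}(4,\CC)$ preserves each component of $MI(c)$.

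Following Vakil~\cite{Va}, a {\em singularity type} is a class of germs under the equivalence relation generated by smooth morphisms.

We shall need two facts about a smooth projective surface $S$~\cite{Laz}. The first is the Kawamata--Viehweg theorem: if an integral divisor $L$ is numerically equivalent to $P+\Delta$, where $P$ is nef and big, and $\Delta$ has simple normal crossings and coefficients in $[0,1)$, then $H^i(K_S+L)=0$ for $i>0$. The second is the Zariski decomposition: a big divisor $L$ is a sum $P+N$ of $\mathbb{Q}$-divisors, with $P$ nef, $N$ effective, $P\cdot N=0$, $N^2\leq0$, and $P^2$ equal to the volume of $L$.

\section{Instanton bundles from space curves}\label{curves}

Throughout this section $r\geq4$, and we fix a decomposition $r=r_1+r_2$ with $r_1,r_2\geq2$.

\subsection{Commuting pairs}

Write $I=(u,s)$ and $J=\binom{t}{v}$, where $u$ has $r_1$ columns and $t$ has $r_1$ rows. Equation~\eqref{adhm} becomes
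\begin{gather}
[A,B]+ut+sv=0.\label{split}
\end{gather}
It is satisfied if $[A,B]=0$ and $u=v=0$, whatever $s$ and $t$ are. In particular we may take $B=0$ and arbitrary $A,s,t$. We shall see in a moment that a general datum of this form is regular. These data give a family of dimension $c^2+2rc$ in $\cM_{r,c}$, and this exceeds $4rc$ as soon as $c>2r$.

A commuting pair $(A,B)$ is the same thing as a sheaf $\cQ$ on $Z$ with an isomorphism $\pi_\ast\cQ\simeq\cO^c$. The matrices $A$ and $B$ describe multiplication by $x$ and $y$, and the correspondence holds in families.

Let $C\subset Z$ be a compact nodal curve of degree $c$, and let $\theta$ be a line bundle on $C$ with $H^\ast(\theta)=0$. Put $\theta'=\omega_C\otimes\theta^{-1}$. Then $\pi_\ast\theta(1)$ is trivial, and its dual is $\pi_\ast\theta'(1)$. For $\cQ=\theta(1)$, the columns of $u,s$ are therefore sections of $\theta(2)$, and the rows of $t,v$ are sections of $\theta'(2)$. We write
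\[
u\cdot t+s\cdot v\in H^0(\omega_C(4))
\]
for the sum of the products of corresponding sections.

A datum with $u=v=0$ is regular precisely when $s$ generates $\theta(2)$ and $t$ generates $\theta'(2)$. Both line bundles are globally generated, since their direct images are. As $r_1,r_2\geq2$, general $s$ and $t$ give a regular datum. The case $B=0$ is that of curves in the plane $y=0$.

\begin{Theorem}\label{four}
If $r\geq4$, then $c^2+2rc\leq\dim\cM_{r,c}\leq c^2+4rc$.
\end{Theorem}

\begin{proof}
The lower bound has just been proved. Tensoring~\eqref{monad} with its dual, we represent $\cG(-2)$ by a complex in degrees $-2,\dots,2$, whose term of degree $i$ is a sum of copies of $\cO(i-2)$. Hence $H^2(\cG(-2))$ is a quotient of the space of sections of the last term, which has dimension $c^2$. By~\eqref{plane}, $h^2(\cG)\leq h^2(\cG(-2))$, and we apply~\eqref{tangent}.
\end{proof}

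We now look for a condition under which our bundles have no other deformations. The additive group $\Mat_{r_2,r_1}(\CC)$ acts on solutions of~\eqref{split} by $(u,v)\mapsto(u+s\gamma,v-\gamma t)$. This gives a complex of vector spaces
\begin{gather}
0\to\Mat_{r_2,r_1}(\CC)\to H^0(\theta(2))^{r_1}\oplus H^0(\theta'(2))^{r_2}\to H^0(\omega_C(4)),\label{petri}
\end{gather}
with maps $\gamma\mapsto(s\gamma,-\gamma t)$ and $(u,v)\mapsto u\cdot t+s\cdot v$.

\begin{Proposition}\label{local}
Suppose that $(C,\theta,s,t)$ defines a regular datum, with bundle $E$, and that~\eqref{petri} is exact. Then, near this datum, the scheme of solutions of~\eqref{split} is the product of the scheme $[A,B]=0$ and an affine space. The germ of $\cM_{r,c}$ at $E$ is smooth over the germ of the Hilbert scheme at $C$.
\end{Proposition}

\begin{proof}
After a linear change of $x,y$, we may assume that $x$ separates the points of a general fibre $C_\zeta$ of $\pi|_C$. For the pair $(A,B)$ defined by $\theta$, and for general $\zeta$, we have
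\[
\tr\bigl(A^k(ut+sv)\bigr)(\zeta)=\sum_{z\in C_\zeta}x(z)^k\,\frac{u\cdot t+s\cdot v}{d\zeta}(z).
\]
These traces vanish for $k=0,\dots,c-1$ only if $u\cdot t+s\cdot v=0$.

Choose a complement $N$ to the image of $\Mat_{r_2,r_1}(\CC)$ in the space of pairs of matrices $(u,v)$. It remains a complement for nearby $s,t$. Near our datum, the scheme~\eqref{split} is therefore the product of $\Mat_{r_2,r_1}(\CC)$ and of the slice on which $(u,v)\in N$.

Since $\tr(A^k[A,B])=0$ identically, the ideal of the slice contains all coefficients of $\tr(A^k(ut+sv))$. These are linear forms on $N$ with coefficients depending on $A,s,t$, and we have just seen that they span $N^\ast$ at our point. By Nakayama's lemma the ideal contains $N^\ast$. The slice is thus defined by $u=v=0$ and $[A,B]=0$, which proves the first statement.

A flat deformation of the sheaf $\theta(1)$ is locally generated by one element, so it is a line bundle on a flat deformation of $C$. Conversely, line bundles extend to any deformation of a curve, and so does the trivialisation of the direct image. The scheme $[A,B]=0$ is therefore smooth over the Hilbert scheme. The resulting morphism is ${\rm GL}(c,\CC)$-invariant, and it descends to $\cM_{r,c}$.
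\end{proof}

\subsection{The choice of the curve}

Exactness of~\eqref{petri} requires the genus of $C$ to be large compared with its degree. We shall find suitable curves on an arbitrary surface.

\begin{Lemma}\label{nodal}
Let $\Sigma\subset\PP^3$ be a smooth surface, and $D$ a very ample divisor on $\Sigma$ with $\dim|D|\geq4\deg D+3$. Then, for some $k$, there exist a nodal curve $C\in|kD|$, an acyclic line bundle $\theta$ on $C$, and generating sections $s,t$, such that~\eqref{petri} is exact.
\end{Lemma}

\begin{proof}
Put $N=2\deg D$. We begin with an auxiliary linear problem. Suppose that, for $i=1,\dots,k$, we are given a smooth curve $X_i\in|D|$, an acyclic line bundle $\theta_i$ on it, a row $s_i\in H^0(\theta_i(2))^{r_2}$ and a column $t_i\in H^0(\theta_i'(2))^{r_1}$. Suppose also that, for each ordered pair $i\neq j$, we have a set $P_{ij}\subset X_i\cap X_j$ of $N+1$ points. Consider the equations
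\begin{gather}
u_i(z)\cdot t_j(z)+s_i(z)\cdot v_j(z)=0,\qquad i\neq j,\quad z\in P_{ij},\label{aux}
\end{gather}
for $u_i\in H^0(\theta_i(2))^{r_1}$ and $v_j\in H^0(\theta_j'(2))^{r_2}$. We call the configuration {\em good} if every solution has the form $u_i=s_i\gamma$, $v_j=-\gamma t_j$ for a unique $\gamma$. This is an open condition.

We first exhibit a degenerate good configuration. Let all $X_i$ be the same curve $X=\{f=0\}$, and all $\theta_i$ the same line bundle $\theta_X$. The spaces $U=H^0(\theta_X(2))$ and $U'=H^0(\theta_X'(2))$ have dimension $N$. Choose two general sets $P,P'$ of $N+1$ points on $X$, and put $P_{ij}=P$ for $i<j$ and $P_{ij}=P'$ for $i>j$. Divide the indices into three consecutive blocks. Choose $k$, $s_i$ and $t_i$ so that, within each block, the $s_i$ span $U^{r_2}$ and the $t_i$ span $U'^{\,r_1}$.

Let $G,G'$ be distinct blocks, and consider~\eqref{aux} for $i\in G$, $j\in G'$. At each point $z$ the matrices formed by the $s_i(z)$ and by the $t_j(z)$ have ranks $r_2$ and $r_1$. Hence there is a unique matrix $\gamma(z)$ with
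\[
u_i(z)=s_i(z)\gamma(z),\qquad v_j(z)=-\gamma(z)t_j(z).
\]
Since the $s_i$ span $U^{r_2}$, multiplication by any entry of $\gamma(z)$ preserves the image of $U$ in $\CC^{N+1}$. This image is a hyperplane, and all coefficients of its equation are nonzero, because the points are general. Therefore $\gamma(z)=\gamma_{GG'}$ is independent of $z$. Evaluation is injective on $U$ and $U'$, so $u_i=s_i\gamma_{GG'}$ and $v_j=-\gamma_{GG'}t_j$. The first equality shows that $\gamma_{GG'}$ depends only on $G$, and the second that it depends only on $G'$. As there are three blocks, all these matrices coincide, and the configuration is good.

Next we separate the curves. By the assumption on $\dim|D|$, a general member $\{f'=0\}$ of $|D|$ passes through $2N+2$ general points of $X$. We may therefore assume that $P\cup P'$ consists of simple zeros of $f'|_X$. Put $X_i=\{f+\lambda f_i=0\}$, where $\lambda\neq 0$ is small and $f_i$ is a general section close to $i\cdot f'$. The intersection $X_i\cap X_j$ is cut out on $X_i$ by $f_i-f_j$, so it has a point close to each point of $P\cup P'$. Deforming the line bundles and the sections as well, we obtain a good configuration such that $C=\bigcup X_i$ is nodal and the $P_{ij}$ are disjoint sets of nodes.

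It remains to glue the $\theta_i$. Orient each node in $P_{ij}$ from $X_i$ to $X_j$, orient the remaining nodes arbitrarily, and choose local coordinates and trivialisations at all of them. Let $\theta_\epsilon$ be the sheaf of meromorphic sections $(\sigma_i)$ of the $\theta_i$ which are regular outside the nodes and satisfy, at each node $z$ oriented from $X_i$ to $X_j$, the following condition: $\sigma_i$ is regular, and $\sigma_j$ has at most a simple pole with residue $\epsilon\sigma_i(z)$. These sheaves form a flat family. Its member at $\epsilon=0$ is $\bigoplus\theta_i$, and for small $\epsilon\neq0$ we obtain acyclic line bundles on $C$.

The sheaf $\theta_\epsilon'$ has a similar description, with $\sigma_j'$ regular and $\sigma'_i$ having residue $-\epsilon\sigma_j'(z)$. The spaces $H^0(\theta_\epsilon(2))$ and $H^0(\theta_\epsilon'(2))$ form vector bundles near $\epsilon=0$, so we can extend $(s_i)$ and $(t_i)$ to small $\epsilon$. At $z\in P_{ij}$, the residue of $u\cdot t+s\cdot v$ along $X_j$ is $\epsilon$ times the left-hand side of~\eqref{aux}. Dividing by $\epsilon$ and using semicontinuity, we conclude that~\eqref{petri} is exact for small $\epsilon\neq0$. It is then exact for general $s,t$, and these generate.
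\end{proof}

We can now compare the two moduli problems. Passing from one curve to another on a common surface is a standard device in the study of space curves (cf.~\cite{Kl}).

\begin{Theorem}\label{univ}
Fix $r\geq4$, and let $\mathcal{H}$ be the Hilbert scheme of smooth connected curves in $\PP^3$.
\begin{itemize}\itemsep=0pt
\item[$(i)$] A singularity type occurs on $\cM_{r,c}$, for some $c$, if and only if it occurs on $\mathcal{H}$.
\item[$(ii)$] Every irreducible component of $\mathcal{H}$ is the target of a dominant rational map from an irreducible component of some $\cM_{r,c}$.
\end{itemize}
\end{Theorem}

\begin{proof}
Let $C$ be a curve on a smooth surface $\Sigma\subset\PP^3$ of degree $e$. We have forgetful maps between functors of embedded deformations
\begin{gather}
\Def(C)\longleftarrow\Def(C\subset\Sigma)\longrightarrow\Def(\Sigma,\cO_\Sigma(C)).\label{roof}
\end{gather}
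The obstructions to lifting the equation of $\Sigma$, and the section defining $C$, lie in $H^1(\cI_C(e))$ and in $H^1(\cO_\Sigma(C))\simeq H^1(\cI_C(e-4))^\ast$, respectively. If these two groups vanish, both maps are smooth.

Now let $C_0\in\mathcal{H}$. For large $e$ it lies on a smooth surface $\Sigma$ of degree $e$, the two groups vanish for $C_0$, and $C_0^2<0$. Let $H$ be the hyperplane class and $D=C_0+mH$. For large $m$, the divisor $D$ satisfies the assumptions of Lemma~\ref{nodal}, and $D-eH$ is ample. Let $C\in|kD|$ be the curve given by the lemma. Since $H^1(\cI_C(j))\simeq H^1(\cO_\Sigma(jH-C))$, the two groups vanish for $C$ as well, by the Kodaira vanishing theorem.

As $H^1(\cO_\Sigma)=0$, a line bundle has at most one extension to an infinitesimal deformation of $\Sigma$. The obstruction is additive under tensor products, and it vanishes for $\cO_\Sigma(H)$. Since $C\sim kC_0+kmH$, it follows that
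\[
\Def(\Sigma,\cO_\Sigma(C))=\Def(\Sigma,\cO_\Sigma(C_0)).
\]
By~\eqref{roof}, the Hilbert scheme has the same singularity type at $C$ and at $C_0$. After a projective transformation $C$ is disjoint from $\ell$, and Proposition~\ref{local} gives a point $E\in\cM_{r,c}$ with this singularity type.

Each bundle close to $E$ determines a curve $C$. The curve determines $\Sigma$, which is the only surface of degree $e$ containing it. It also determines $C_0$, because $\operatorname{Pic}\Sigma$ is torsion-free and $C_0^2<0$. The map $E\mapsto C_0$ has an algebraic graph, and it is open, owing to the smoothness of the maps above. If $C_0$ lies on a single component of $\mathcal{H}$, some component of $\cM_{r,c}$ through $E$ therefore dominates it. This proves~(ii).

For the converse in~(i), let $E$ be any instanton bundle. For large $n$, a general choice of $r-1$ sections of $E(n)$ gives an exact sequence
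\[
0\to\cO(-n)^{r-1}\to E\to\cI_C((r-1)n)\to0,
\]
with $C$ smooth and connected. Deformations of this sequence are smooth over those of $E$, since $H^1(E(n))=0$. They are smooth over those of $\cI_C$, i.e.\ over the Hilbert scheme, since
\[
\Ext^2\bigl(\cI_C((r-1)n),\cO(-n)\bigr)\simeq H^1(E(n-4))^\ast=0.
\]
Finally, a framing of $E$ extends to every deformation.
\end{proof}

\begin{Corollary}
For every $r\geq4$, some $\cM_{r,c}$ has a generically nonreduced component, and some $\cM_{r,c}$ has a component which is not unirational.
\end{Corollary}

\begin{proof}
Apply~(i) to a general point of Mumford's nonreduced component~\cite{Mu}. Apply~(ii) to a component of nonspecial curves of genus $25$. It dominates the moduli space of curves of this genus, which is of general type~\cite{HM}.
\end{proof}

\section{An upper bound in ranks 2 and 3}

In low rank the dimension cannot grow quadratically. The reason is that a large $H^2(\cG)$ forces $E$ to be very unstable on some surface, and the vanishing~\eqref{van} limits this instability.

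Let $E$ be an instanton bundle, and $S\subset\PP^3$ an integral surface of degree $e$. We consider resolutions $\nu:\tilde S\to S$, and write $h$ for the pullback of the hyperplane class.

\begin{Lemma}\label{big}
If $\cO(F)$ is a subsheaf of $\nu^\ast E$ or of $\nu^\ast E^\ast$, then $F-eh$ is not big.
\end{Lemma}

\begin{proof}
It is enough to treat $E$. Suppose that $F-eh$ is $\mathbb{Q}$-linearly equivalent to an effective $\mathbb{Q}$-divisor $\Delta$. After further blow-ups, $\Delta$ has simple normal crossings. By the Kawamata--Viehweg theorem,
\[
K_{\tilde S}+F-eh-\lfloor\Delta\rfloor+kh
\]
has no higher cohomology for $k\geq1$. Its Euler characteristic is a polynomial of degree $2$ in $k$, so it has a section for some $k\leq3$. Thus $K_{\tilde S}+F+(3-e)h$ is effective. Since $\nu_\ast\omega_{\tilde S}\subset\omega_S=\cO_S(e-4)$, we obtain a nonzero section of $E|_S(-1)$. This contradicts~\eqref{van}.
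\end{proof}

\begin{Lemma}\label{higgs}
Let $r=3$. If $H^0(\cG|_S(-a))\neq0$, then $a\leq\max\{6e,\sqrt{12c}\}$.
\end{Lemma}

\begin{proof}
Suppose that $a>\sqrt{12c}$, and let $\psi$ be a nonzero section. The coefficients of its characteristic polynomial are sections of negative line bundles, so $\psi$ is nilpotent. Replacing $(\psi,a)$ by $(\psi^2,2a)$ if necessary, we may assume that $\psi$ has generic rank $1$.

On a suitable resolution, the flag $\operatorname{Im}\psi\subset\operatorname{Ker}\psi$ extends to a flag of subbundles of $\nu^\ast E$. Write its successive quotients as $\cO(F_1)$, $\cO(F_2-F_1)$, $\cO(-F_2)$. Then $\cO(F_1)\subset\nu^\ast E$ and $\cO(F_2)\subset\nu^\ast E^\ast$. Put $L=F_1+F_2$ and $D=F_1-F_2$. The section $\psi$ shows that $L-ah$ is effective, and computing $c_2(\nu^\ast E)$ gives
\[
4ce=-L^2-3D^2.
\]
Let $L=P+N$ be the Zariski decomposition. We have $L^2\leq P^2$ and $P^2\geq a^2e\geq12ce$. Hence $-D^2\leq\frac49P^2$.

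Interchanging $F_1$ and $F_2$ if necessary, we may assume that $P\cdot D\geq0$. Then $\frac23P+D$ has nonnegative square and positive intersection with $P$, so it is pseudo-effective. Since
\[
2F_1=\tfrac13L+\tfrac23N+\bigl(\tfrac23P+D\bigr),
\]
the divisor $F_1-\frac a6h$ is pseudo-effective. Lemma~\ref{big} now implies $a\leq6e$.
\end{proof}

\begin{Theorem}\label{upper}
Let $E\in\cM_{r,c}$ with $r\leq3$. Then $H^1(\End E(-k))=0$ for $k>42\sqrt c$, and $\dim T_E\cM_{r,c}\leq252\,c^{3/2}$.
\end{Theorem}

\begin{proof}
Adding a trivial summand, we may assume that $r=3$. Let $k$ be the largest integer with $H^1(\cG(-k))\neq0$, and let $\xi$ be a nonzero element of this group. By~\eqref{plane},
\begin{gather}
h^1(\cG(j-k))\leq6c(j+1)\qquad\text{for $0\leq j<k$}.\label{linear}
\end{gather}
Take $j=\lfloor6\sqrt c\rfloor$, and suppose that $k>j$. Since $\binom{j+3}{3}>6c(j+1)$, the class $\xi$ is annihilated by a nonzero form of degree $j$.

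Multiply $\xi$ by the irreducible factors of this form, one at a time, until the product vanishes. We find an irreducible form $f$ of degree $e\leq j$, and an integer $a\geq k-j$, such that
\[
f:\ H^1(\cG(-a-e))\to H^1(\cG(-a))
\]
is not injective. Therefore $H^0(\cG|_S(-a))\neq0$ for $S=\{f=0\}$. Lemma~\ref{higgs} gives $a\leq36\sqrt c$, and so $k\leq42\sqrt c$.

By Serre duality, $h^2(\cG)=h^1(\cG(-4))$. This is zero if $k<4$, and at most $6c(k-3)$ otherwise, by~\eqref{linear}. The last statement follows from~\eqref{tangent}.
\end{proof}

\section{Examples of rank 2}

We shall now show that the exponent $3/2$ is attained by mathematical instantons.

\subsection{Two skew lines}

Let $\beta:Y\to\PP^3$ be the blow-up of two skew lines $L_1,L_2$, with exceptional divisors $D_1,D_2$. The lines meeting both $L_1$ and $L_2$ are the fibres of a $\PP^1$-bundle $p:Y\to Q=\PP^1\times\PP^1$, and $D_1,D_2$ are disjoint sections of $p$. Write
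\[
\cO(k;a,b)=\beta^\ast\cO(k)\otimes p^\ast\cO(a,b).
\]
The divisors $D_1$ and $D_2$ are defined by sections $z$ of $\cO(1;-1,0)$ and $w$ of $\cO(1;0,-1)$. On $D_1\simeq Q$, the bundle $\cO(1;0,0)$ restricts to $\cO(0,1)$, and the normal bundle is $\cO(-1,1)$. The map $\beta$ contracts the lines $\PP^1\times\{\eta\}$ in $D_1$ and the lines $\{\xi\}\times\PP^1$ in $D_2$. We call these the first and the second ruling of $Q$.

\begin{Lemma}\label{descent}
Let $\cF$ be a rank $2$ bundle on $Y$ with determinant $\cO(0;-1,-1)$, which is isomorphic to $\cO\oplus\cO(-1)$ on every contracted line. Suppose that $\cF(-1;0,0)$ is acyclic and that $c=-\chi(\cF)>0$. Then $E=(\beta_\ast\cF)(1)$ belongs to $MI(c)$. If $m_i=1-\chi(\cF|_{D_i})\geq2$ for $i=1,2$, then $E$ determines $\cF$.
\end{Lemma}

\begin{proof}
On $D_1$ we have an exact sequence
\begin{gather}
0\to\cO(0,-m_1)\to\cF|_{D_1}\to\cQ_1\to0,\qquad\cQ_1=\cO(-1,m_1-1),\label{onD}
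\end{gather}
and there is a similar one on $D_2$. Let $\cF'$ be the kernel of $\cF\to\cQ_1\oplus\cQ_2$. It is locally free, with determinant $\cO(-2;0,0)$. Its restriction to $D_1$ is an extension of $\cO(0,-m_1)$ by $\cO(0,m_1-2)$, and similarly for $D_2$. Thus $\cF'$ is trivial on all contracted lines, and so it is the pullback of a vector bundle. Since $R\beta_\ast\cQ_i=0$, we conclude that $\cF'=\beta^\ast E(-1)$ and $R\beta_\ast\cF=E(-1)$.

It follows that $c_1(E)=0$, $H^\ast(E(-2))=0$ and $c_2(E)=-\chi(E(-1))=c$. Suppose that $H^0(E)\neq0$, and let $k\geq0$ be maximal with $H^0(E(-k))\neq0$. Then $E$ is an extension of $\cI_\Gamma(-k)$ by $\cO(k)$, where $\Gamma$ is a curve of degree $c+k^2>0$.Hence $H^2(E(-2))$ surjects onto $H^2(\cI_\Gamma(-k-2))\simeq H^1(\cO_\Gamma(-k-2))\neq0$, a contradiction.

If $m_i\geq2$, then $E(-1)|_{L_i}\simeq\cO(m_i-2)\oplus\cO(-m_i)$ has a canonical quotient $\cO(-m_i)$. The kernel of the map from $\cF'$ to the pullbacks of these two quotients is $\cF(-D_1-D_2)$.
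\end{proof}

\subsection{A spectral curve}

Fix an even integer $d\geq2$ and put $\omega=e^{\pi i/d}$. Let $S\subset Q$ be the curve of bidegree $(d,d)$ defined, in affine coordinates, by
\[
q=\prod_{k=0}^{d-1}(\xi\eta-\omega^k).
\]
Up to a change of coordinates, it is the spectral curve of an axially symmetric hyperbolic monopole~\cite{At,NR}. It is reduced and contains no line of either ruling. We write $2S$ for the curve $q^2=0$.

On $S$ we have $\xi^{2d}=\eta^{-2d}$, so $\cO_S(d,-d)$ has trivial square. The restriction map $\operatorname{Pic}(2S)\to\operatorname{Pic}(S)$ is surjective, and its kernel is divisible. Hence $\cO_S(d,-d)$ extends to a line bundle $\tau$ on $2S$ with $\tau^2\simeq\cO$.

The following vanishing is familiar from the theory of monopoles. We give a direct proof.

\begin{Lemma}\label{theta}
The line bundle $\tau(i-1,d-1-i)|_S$ is acyclic for $0\leq i\leq d$.
\end{Lemma}

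\begin{proof}
This line bundle is the cokernel of
\[
q:\ \cO(i-1,-1-i-d)\to\cO(i+d-1,-1-i).
\]
Both sheaves have cohomology only in degree $1$, of dimension $i(i+d)$, so we must show that $q$ is injective on $H^1$. The source has the basis $\xi^a\eta^{-b}$ with $0\leq a<i$, $1\leq b\leq i+d$. In the target the range is $0\leq a<i+d$, $1\leq b\leq i$, and other monomials count as zero.

Multiplication by $q$ preserves $a+b$. It therefore suffices to consider an element of the kernel of the form $\eta^{-k}P(\xi\eta)$. The polynomial $qP$ in $\xi\eta$ has degree less than $i+d$. It involves only exponents $a$ such that $k-a$ lies in $[1-d,0]\cup[i+1,i+d]$. These two intervals cover only $d$ residue classes modulo $i+d$. Thus $qP$ has at most $d$ terms, all of degree less than $2d$. Since it vanishes at $1,\omega,\dots,\omega^{d-1}$, Vandermonde's determinant shows that $qP=0$.
\end{proof}

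\subsection{Bundles on the quadric}

Put $\cN_1=\tau(-1,d)$ and $\cN_2=\tau(2d,d-1)$. These line bundles need not extend to $Q$, but their sum does.

\begin{Lemma}\label{extend}
For every integer $m\geq26d^2-d$ there is a rank $2$ bundle $\cV$ on $Q$, with determinant $\cO(2d-1,2d-1)$ and with $\cV|_{2S}\simeq\cN_1\oplus\cN_2$, such that:
\begin{itemize}\itemsep=0pt
\item[$(i)$] $\cV$ is simple, $H^2(\End\cV)=0$, and $c_2(\cV(-S))=m$;
\item[$(ii)$] $\cV_1=\cV(-S)$ is $\cO\oplus\cO(-1)$ on every line of the first ruling;
\item[$(iii)$] $\cV_2=\operatorname{Ker}(\cV\to\cN_2)$ is $\cO\oplus\cO(-1)$ on every line of the second ruling.
\end{itemize}
\end{Lemma}

\begin{proof}
By Lemma~\ref{theta}, $H^1(S,\tau(a,b))=0$ whenever $a,b\geq-1$ and $a+b\geq d-2$. Hence $H^1(2S,\cN_i(2d-1,0))=0$. The first projection is finite on $2S$, so the bundles $\cN_i(2d,0)$ are globally generated. Their sum has a nowhere vanishing section. It is therefore an extension of $M|_{2S}$ by $\cO_{2S}$, where $M=\cO(6d-1,2d-1)$.

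Let $\Gamma\subset Q-S$ consist of $m+6d^2-4d$ general points. This number is at least $(8d-1)(4d-1)$, so
\begin{gather}
H^0(\cI_\Gamma(8d-2,4d-2))=0.\label{points}
\end{gather}
Consider the exact sequence
\[
\Ext^1(\cI_\Gamma M,\cO(-2S))\to\Ext^1(\cI_\Gamma M,\cO)\to H^1(2S,M^{-1})\to\Ext^2(\cI_\Gamma M,\cO(-2S)).
\]
The last group is dual to $H^0(\cI_\Gamma(8d-3,4d-3))=0$, so our extension lifts to $Q$. This vanishing persists if one point is removed from $\Gamma$. By the Cayley--Bacharach criterion \cite[Theorem~5.1.1]{HuL}, the first group contains a locally free extension. Adding a general multiple of its image, we obtain a locally free lift
\[
0\to\cO\to\cV(2d,0)\to\cI_\Gamma M\to0.
\]
The bundle $\cV$ has the required Chern classes and the required restriction to $2S$.

The bundle $\End_0\cV$ of traceless endomorphisms has a filtration with quotients $M^{-1}$, $\cI_\Gamma$ and $\cI_\Gamma^2M$. Therefore~\eqref{points} gives
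\begin{gather}
H^0(\End_0\cV(2d-1,2d-1))=0.\label{prior}
\end{gather}
This implies (i), and it is an open condition.

To obtain (ii) and (iii), we deform $\cV$, keeping fixed its determinant and the isomorphism on $2S$. By~\eqref{prior} and Serre duality, the obstruction space $H^2(\End_0\cV(-2S))$ vanishes. The base $T$ of the versal deformation is thus smooth, with tangent space $H^1(\End_0\cV(-2S))$.

Let $R$ be a line of the $i$-th ruling. The Kodaira--Spencer map of $\cV_i|_R$ is the composition
\[
H^1(\End_0\cV(-2S))\to H^1(R,\End_0\cV(-2S))\to H^1(R,\End_0\cV_i).
\]
The first map is onto, because $H^2(\End_0\cV(-2S-R))=0$ by~\eqref{prior}. The second is onto, because it is induced by a map of sheaves with cokernel supported on the finite set $R\cap S$. Hence $T$ induces a versal deformation of $\cV_i|_R$.

This bundle has degree $-1$, and in a versal family the type $\cO(k)\oplus\cO(-k-1)$ occurs in codimension $2k$. The pairs $(\cV,R)$ violating (ii) or (iii) thus have codimension at least $2$ in $T\times\PP^1$, and a general point of $T$ has the required properties.
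\end{proof}

\subsection{A family of instantons}

Let $c\geq27d^2$, $n=d+1$ and $m=c+1-nd$, and fix $\cV$ as in Lemma~\ref{extend}. Our parameters are collections
\[
g=(g_j)_{n/2<j<n},\qquad g_j\in H^0(Q,\cO(d+j,d-j)).
\]
They form a vector space of dimension
\begin{gather}
\sum_{n/2<j<n}(n^2-j^2)=\tfrac{5}{24}\,d(d+1)(d+2).\label{count}
\end{gather}
Put $G=w^nq-\sum z^jw^{n-j}g_j$, which is a section of $\cO(n;d,-1)$. Let $\cL$ be the line bundle $p^\ast\tau\otimes\cO(n;d-1,d-1)$ on $p^{-1}(2S)$. We define $\cF_g$ to be the kernel, and $\cP_g$ the image, of the composition
\[
p^\ast\cV\longrightarrow p^\ast\cN_1\oplus p^\ast\cN_2\xrightarrow{(G,\;z^n)}\cL.
\]

\begin{Proposition}\label{family}
Each $\cF_g$ satisfies the assumptions of Lemma~\ref{descent}, with $m_1=m_2=m$. The resulting bundles $E_g\in MI(c)$ form an algebraic family and are pairwise nonisomorphic.
\end{Proposition}

\begin{proof}
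Away from $D_1$ the map to $\cL$ is surjective, so $\cF_g$ is locally free there. Since $G$ vanishes on $D_2$, we have $\cF_g|_{D_2}=\cV_2$.

Near a point of $D_1$ choose trivialisations with $w=1$. Write $G=q-\phi$, where $\phi=\sum z^jg_j$. Because $2j>n$, we have $\phi^2=z^{n+1}\psi$ with $\psi$ regular. The sheaf $\cF_g$ consists of pairs $(a,b)$ such that $a(q-\phi)+bz^n$ is divisible by $q^2$. It has the basis
\begin{gather}
(q+\phi,\;z\psi),\qquad(z^n,\;\phi-q).\label{basis}
\end{gather}
Indeed, the first vector maps to $q^2$, and the second generates the relations between $q-\phi$ and $z^n$. Hence $\cF_g$ is locally free, with determinant $\cO(0;-1,-1)$, and these bundles form a flat family. Setting $z=0$ in~\eqref{basis} shows that $\cF_g|_{D_1}=\cV(-S)=\cV_1$. The condition on contracted lines now follows from Lemma~\ref{extend}.

Since $Rp_\ast\cO(-1;0,0)=0$, the acyclicity of $\cF_g(-1;0,0)$ is equivalent to that of $\cP_g(-1;0,0)$. Locally on $Q$, the direct image of $\cL(-1;0,0)$ consists of polynomials of degree less than $n$ in $z$. We identify it with $R=\cO_Q[z]/(q^2,z^n)$. It surjects onto the direct image of $(\cL/\cP_g)(-1;0,0)$, which is $R/(q-\phi)$. Therefore $Rp_\ast\cP_g(-1;0,0)$ is a sheaf $\Theta$, given locally by
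\[
(q-\phi)R\simeq\cO_Q[z]/(q+\phi,z^n).
\]
Here we have used $q^2\equiv(q-\phi)(q+\phi)$ modulo $z^n$.

Filter $\Theta$ by the powers of $z$. The $i$-th quotient, for $0\leq i\leq d$, is the line bundle on $S\subset D_1$ generated by $z^iG$. It is the restriction of $p^\ast\cN_1\otimes\cO(-1;0,0)\otimes\cO(-iD_1)$, i.e.\ $\tau(i-1,d-1-i)|_S$. By Lemma~\ref{theta}, $\Theta$ is acyclic.

The same filtration gives $\chi(\Theta(1,0))=\chi(\Theta(0,1))=nd$. Hence $\chi(\cF_g(-D_i))=-nd$, and $-\chi(\cF_g)=m_i-1+nd$ for $i=1,2$. Since $m_1=c_2(\cV_1)=m$, we have $m_2=m$, and the charge is $c$.

Suppose finally that $E_g\simeq E_{g'}$. Lemma~\ref{descent} gives an isomorphism $\cF_g\to\cF_{g'}$. Over $Q-S$ it is an automorphism of $p^\ast\cV$, so it is the pullback of an automorphism of $\cV|_{Q-S}$. Restriction to $D_1$ shows that the latter extends to an automorphism of $\cV(-S)$, and is therefore a scalar. Thus $\cF_g=\cF_{g'}$ inside $p^\ast\cV$. Applying $(q-\phi',z^n)$ to the second vector in~\eqref{basis}, we see that $q^2$ divides every $g_j-g_j'$. As $d-j<2d$, this forces $g=g'$.
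\end{proof}

In order to distinguish components, we bound the tangent space at $g=0$.

\begin{Lemma}\label{tan}
There is an absolute constant $K$ such that $h^1(\End E_0)\leq K(c+d^3)$.
\end{Lemma}

\begin{proof}
We drop the subscript $0$. By adjunction, $H^1(\End E)=\Ext^1(\cF',\cF)$, where $\cF'=\beta^\ast E(-1)$. Its dimension is at most the sum of the dimensions of $\Ext^1(\cF,\cF)$ and of the two groups $\Ext^2(\cQ_i,\cF)$. By~\eqref{onD},
\[
\Ext^2(\cQ_1,\cF)=H^1\bigl(Q,\cV_1\otimes\cQ_1^{-1}(-1,1)\bigr)=H^1(Q,\cO(0,2-2m)).
\]
This has dimension $2m-3$, and the same holds for $\cQ_2$.

The dimension of $\Ext^1(\cF,\cF)$ is bounded by the sum of those of
\[
H^1(\End\cV),\qquad\Hom(p^\ast\cV,\cP),\qquad\Ext^1(\cP,\cP),\qquad\Ext^2(\cP,p^\ast\cV).
\]
The first equals $4m-5$, by Riemann--Roch and Lemma~\ref{extend}(i).

The sheaf $\cP=(q,z^n)\cL$ is an extension of two line bundles on $p^{-1}(S)$, generated by $q$ and by $z^n$. These line bundles, and the two summands of $p^\ast\cV$ on $p^{-1}(S)$, are restrictions of bundles $\cO(k;a,b)$ with $|k|,|a|,|b|=O(d)$. The last three dimensions are therefore bounded by a fixed number of dimensions of cohomology groups of such bundles on the threefold $Y$. Each of these is $O(d^3)$. Since $m\leq c$, the lemma follows.
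\end{proof}

Together with Theorem~\ref{upper}, these two statements give the following result.

\begin{Theorem}\label{growth}
If $r\in\{2,3\}$ and $c\geq3\cdot10^7$, then
\[
8c<\tfrac{1}{680}\,c^{3/2}\leq\dim MI(c)\leq\dim\cM_{r,c}\leq252\,c^{3/2}.
\]
For any $c$, and any even $d\geq2$ with $27d^2\leq c$, the scheme $MI(c)$ has an irreducible component of dimension between $\frac{5}{24}d^3$ and $K(c+d^3)$. In particular, there is an $\varepsilon>0$ such that $MI(c)$ has at least $\varepsilon\log c$ irreducible components.
\end{Theorem}

\begin{proof}
The bundles $E_g$ lie in a single component. Its dimension is at least~\eqref{count}, by Proposition~\ref{family}, and at most $K(c+d^3)$, by Lemma~\ref{tan}. For $d^3\geq c$ these bounds differ by a constant factor. Letting $d$ run through a geometric progression with sufficiently large ratio, between $c^{1/3}$ and $(c/27)^{1/2}$, we obtain components of distinct dimensions. This proves the last two statements.

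Now let $c\geq3\cdot10^7$, and take the largest admissible $d$. Then $d\geq1054$ and $d+2>(c/27)^{1/2}$, so that~\eqref{count} exceeds
\[
\tfrac{5}{24}\cdot0.997\cdot(c/27)^{3/2}>\tfrac1{680}\,c^{3/2}>8c.
\]
The map $E\mapsto E\oplus\cO$ embeds $\cM_{2,c}$ in $\cM_{3,c}$, and the upper bound is Theorem~\ref{upper}.
\end{proof}

\end{document}
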